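\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Ch}{Ch}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title[Uniform asymptotics for the quintic]{Higher genus Gromov-Witten theory of the quintic threefold: asymptotics for genus proportional to degree}
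\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the Gromov-Witten invariants $N_{g,d}$ of the quintic threefold which holds uniformly for $2\le g\le\varepsilon d$. It involves only the period of the vanishing cycle of the mirror, so it does not depend on the constants left undetermined by the BCOV Feynman rule. The Gopakumar-Vafa invariants satisfy the same formula, and are therefore positive, if in addition $d$ is prime or $g\le\varepsilon d/\log d$. For fixed $g$ we recover the growth law conjectured by Bershadsky-Cecotti-Ooguri-Vafa.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical overview}

Let $N_{g,d}$ and $n_{g,d}$ be the Gromov-Witten and Gopakumar-Vafa invariants of a smooth quintic threefold $Z$. Higher genus mirror symmetry describes each series $F_g=\sum_d N_{g,d}Q^d$ up to finitely many constants. The number of these constants grows with $g$, and they have been computed only for the first several dozen genera. This has been an obstacle to statements which involve all genera at once. The most basic question of this kind asks for the size of $N_{g,d}$ when both $g$ and $d$ are large. We recall the work closest to ours.

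\begin{itemize}
\item Candelas-de la Ossa-Green-Parkes~\cite{cdgp} for $g=0$, and Bershadsky-Cecotti-Ooguri-Vafa~\cite{bcov} in general, predicted that for fixed $g$ the invariants grow like $d^{2g-3}(\log d)^{2g-2}e^{t_cd}$. The constant in front was derived by Alexandrov-Klemm-Pioline~\cite{akp}. These derivations assume that the conifold point is the dominant singularity. Related conjectures on the mirror map are in~\cite{kr}.
\item Katz-Klemm-Vafa~\cite{kkv} related the joint growth in $g$ and $d$ to the entropy of black holes. Couso-Santamar\'ia-Schiappa-Vaz~\cite{csv} studied the regime $g\asymp d$ numerically and linked it to the large genus behavior of $F_g$. A formula for that behavior on compact threefolds was proposed by Gu-Kashani-Poor-Klemm-Mari\~no~\cite{gkkm}.
\item The Feynman rule of~\cite{bcov} was proved for the quintic by Chang-Guo-Li~\cite{cgl} (see also~\cite{gjr}), and for three weighted hypersurfaces by Lei~\cite{lei}. The conifold gap of~\cite{hkq} was proved by Chang-Guo-You-Zhang~\cite{cgyz}. These theorems contain no estimates in $g$.
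\item In fixed genus there are upper bounds due to Zinger, Iritani and McLean (see~\cite{iritani,mclean}), and large degree asymptotics for $\P^2$ due to Guo-Tian-Xu~\cite{gtx}.
\end{itemize}

\subsection{Setup and past work}

Put $z=5^5q$, $\Delta=1-z$ and $D=q\frac{d}{dq}$. Let
\[ a(s)=5^{-5s}\frac{\Gamma(5s+1)}{\Gamma(s+1)^5},\qquad I_0=\sum_{n\ge0}a(n)z^n,\qquad I_1=\sum_{n\geq 0}\partial_s\bigl(a(s)z^s\bigr)\big|_{s=n}. \]
The mirror map is $Q=e^{-t}$, where $t=-I_1/I_0$. We write $t_c$ for the value of $t$ at the conifold point $z=1$, and $Q_c=e^{-t_c}$. Numerically, $t_c\approx7.59$. The generators of Yamaguchi-Yau~\cite{yy} are
\[ I_{11}=-Dt,\quad A_m=\frac{D^mI_{11}}{I_{11}},\quad B_m=\frac{D^mI_0}{I_0},\quad Y=\frac1\Delta,\quad X=1-Y. \]
With $A=A_1$ and $B=B_1$, they satisfy
\begin{equation}\label{eqn:yy}
A_2=2B^2-2AB-4B_2-X\bigl(A+2B+\tfrac25\bigr).
\end{equation}

Let $\omega_1=\Delta+O(\Delta^2)$ be the vanishing period. By~\cite{cdgp}, the function $I_0-\frac{\sqrt5}{4\pi^2}\omega_1\log\Delta$ is holomorphic at $\Delta=0$, and the \emph{quantum volume} $V\coloneqq4\pi^2\sqrt5\,\omega_1/I_0$ is
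\begin{equation}\label{eqn:V}
V(t)=\frac56t^3-\frac{25\pi^2}{3}t+200\zeta(3)+\sum_{d\ge1}N_{0,d}(2+dt)e^{-dt}.
\end{equation}

We include the usual logarithmic terms in $F_0$ and $F_1$. For $2g-2+m>0$, set
\[ P_{g,m}=(5Y)^{g-1}I_0^{2-2g}I_{11}^m\,(Q\partial_Q)^mF_g. \]
The mirror theorems in genus zero and one say that $P_{0,3}=1$ and that $P_{1,1}$ is an affine function of $A,B,X$. The first of these and~\eqref{eqn:V} give
\begin{equation}\label{eqn:yukawa}
V''(t)=t\,(Q\partial_Q)^3F_0=\frac{5tY}{I_0^2I_{11}^3}.
\end{equation}
Define
\begin{align*}
P(x,y)&=\sum_{2g-2+m>0}\hbar^{g-1}P_{g,m}\frac{x^m}{m!}(1-y)^{2-2g-m}-\Bigl(\frac{\chi(Z)}{24}-1\Bigr)\log(1-y),\\
\cE_1&=A+2B,\qquad \cE_2=B\cE_1-B_2,\qquad \cE_3=B\cE_2-B_3-XB_2-\tfrac25XB,
\end{align*}
and put $\tilde P(x,y)=P(x,y-Bx)$ and $\cE=\frac12\cE_1\partial_x^2+\cE_2\partial_x\partial_y+\frac12\cE_3\partial_y^2$. We use the Feynman rule in its operator form, as in~\cite[\S4]{lei}.

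\begin{thm}[\cite{cgl}]\label{thm:feynman}
Each $P_{g,m}$ lies in $\Q[A,B,B_2,B_3,X]$. The coefficient of $\hbar^{g-1}x^my^n$ in $f\coloneqq\log(e^{\hbar\cE}e^{\tilde P})$ is a polynomial in $X$ of degree at most $3g-3+m$.
\end{thm}

Let $\omega_0=1+O(\Delta)$ be a period which is holomorphic at $\Delta=0$, and let $\tau=\omega_1/\omega_0$. The substitution $I_0\mapsto\omega_0$, $I_{11}\mapsto D\tau$ defines a homomorphism of differential rings over $\Q(q)$, which we denote by a superscript $c$. Set
\[ c_g=\frac{|\mathrm{B}_{2g}|}{2g(2g-2)}, \]
where $\mathrm{B}_{2g}$ is the Bernoulli number.

\begin{thm}[\cite{cgyz}]\label{thm:gap}
For $g\ge2$, the function $R_g(\tau)\coloneqq F_g^c-c_g(5\tau^2)^{1-g}$ is regular at $\tau=0$.
\end{thm}

The possible $\omega_0$ form an affine plane, and~\cite{cgyz} lists its rational points. Every Laurent coefficient involved is a polynomial function on this plane, so the complex points are allowed as well.

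\subsection{Asymptotics in the genus and the degree}

Define
\[ E(t)=\exp\Bigl(\frac{V(t)-tV'(t)}{8\pi^2}\Bigr),\qquad \Gamma^*(k)=\frac{\Gamma(k)}{\sqrt{2\pi}\,k^{k-1/2}e^{-k}}. \]
We will see that $V'/V$ decreases strictly from $+\infty$ on a short interval to the right of $t_c$. When $g/d$ is small, let $t_*$ be the point of this interval at which
\[ (2g-2)\,V'(t_*)=d\,V(t_*). \]
Our main result is the following.

\begin{thm}[\S\ref{sub:gw}]\label{thm:main}
There is $\varepsilon>0$ such that, as $d\to\infty$ and uniformly for $2\le g\le\varepsilon d$,
\[ N_{g,d}=(1+o(1))\;c_g\Bigl(\frac{4\pi^2}{V(t_*)}\Bigr)^{k}\frac{E(t_*)\,e^{dt_*}}{\Gamma^*(k)\sqrt{-2\pi k\,(\log V)''(t_*)}},\qquad k=2g-2. \]
\end{thm}

\begin{thm}[\S\ref{sub:gv}]\label{thm:gv}
There is $\varepsilon>0$ such that $n_{g,d}=(1+o(1))N_{g,d}$ as $d\to\infty$, uniformly for $2\le g\le\varepsilon d/\log d$. For prime $d$ this holds uniformly for $2\le g\le\varepsilon d$. In particular, $n_{g,d}>0$ in these ranges once $d$ is large.
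\end{thm}

For fixed $g$, Theorem~\ref{thm:main} and Lemma~\ref{lem:local} give the prediction of~\cite{bcov,akp}:
\[ N_{g,d}\sim\frac{|\mathrm{B}_{2g}|}{2g\,(2g-2)!}\Bigl(\frac{t_c\log d}{4\pi^2}\Bigr)^{2g-2}d^{2g-3}e^{t_cd}. \]
When $g$ is proportional to $d$, the growth rate is a Legendre transform of $\log V$.

\begin{cor}\label{cor:entropy}
If $d\to\infty$ and $g/d\to\alpha\in(0,\varepsilon)$, then
\[ \frac1d\log\frac{N_{g,d}}{(2g)!}\longrightarrow t_\alpha-2\alpha\log\frac{V(t_\alpha)}{2\pi},\qquad\text{where }2\alpha V'(t_\alpha)=V(t_\alpha). \]
\end{cor}

\begin{rmk}
Suppose that one extrapolates Corollary~\ref{cor:entropy} to large $\alpha$, where $V\approx\frac56t^3$. The largest term of $\sum_gN_{g,d}\lambda^{2g}$ then has logarithm about $\frac23\sqrt{4\pi\lambda/5}\,d^{3/2}$, which is the $d^{3/2}$ law of~\cite{kkv}. We do not prove this law. Our $\varepsilon$ is small and is not made explicit, and black hole entropy concerns $g\asymp d^{3/2}$.
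\end{rmk}

\subsection{Large genus behavior of the potentials}

The proof rests on two estimates in $g$. The first controls the unknown polynomials in Theorem~\ref{thm:feynman}. It does not use mirror symmetry.

\begin{thm}[\S\ref{sub:factorial}]\label{thm:factorial}
There is a constant $C$ such that $|N_{g,d}|\le C^{g+d}(2g)!$ for all $g$ and $d$.
\end{thm}

The second is the leading term of the formula of~\cite{gkkm} in the large radius frame. We need it uniformly up to the conifold point.

\begin{thm}[\S\ref{sub:largeorder}]\label{thm:largegenus}
There is $\rho>0$ such that, for $\Re t\ge t_c$, $0<|t-t_c|\le\rho$ and $g\ge2$,
\[ F_g=c_g\Bigl(\frac{4\pi^2}{V(t)}\Bigr)^{2g-2}\bigl(E(t)+r_g(t)\bigr). \]
The $r_g$ are uniformly bounded. They tend to $0$ uniformly as $g\to\infty$, and each of them tends to $0$ as $t\to t_c$.
\end{thm}

\subsection{Outline}
\begin{itemize}
\item In \S\ref{sec:tame}, we introduce a growth condition which is preserved by graph sums, and we verify it for some Fano varieties and for curves.
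\item In \S\ref{sec:k3}, we degenerate a determinantal quintic along K3 surfaces and prove Theorem~\ref{thm:factorial}.
\item In \S\ref{sec:mirror}, we show that $Q_c$ is the only singularity on the disc $|Q|\le Q_c$.
\item In \S\ref{sec:conifold}, we compare the conifold and large radius frames and prove Theorem~\ref{thm:largegenus}.
\item In \S\ref{sec:asymptotics}, we prove Theorems~\ref{thm:main} and~\ref{thm:gv}.
\end{itemize}

\subsection{Conventions}
\begin{itemize}
\item The letter $C$ denotes a constant which may change from line to line. It never depends on the genus, the degree or the insertions.
\item Invariants are connected unless we say otherwise. Relative contact points are ordered, and cohomology insertions are taken from a fixed basis.
\item For a tuple $\mu$ of integers, $|\mu|$ is the sum of its entries. For $k\geq1$ we write $\sigma_k(\gamma)=(k-1)!\,\tau_{k-1}(\gamma)$.
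\end{itemize}

\section{Tame graph sums}\label{sec:tame}

\subsection{The growth condition}

We consider families of numbers indexed by a genus $g$, possibly an effective curve class $\beta$, and $n$ labels. A label consists of an integer $k_i\ge0$, called its weight, and an element of a fixed finite set. Let $|\beta|$ be the degree of $\beta$ with respect to a fixed ample class.

\begin{defn}
The \emph{size} of an index is $1+g+n+|\beta|+\sum k_i$. A family is \emph{tame} if its members are bounded by $C^{\mathrm{size}}(2g+n)!$.
\end{defn}

The graphs below have a genus attached to each vertex, and they need not be stable.

\begin{lem}\label{lem:graph}
Suppose that a family is a sum over connected decorated graphs $\Gamma$ of genus $g$ with $n$ legs, weighted by $1/|\Aut\Gamma|$, of products of vertex, edge and leg factors. Assume the following:
\begin{enumerate}
\item the vertex factors belong to finitely many tame families;
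\item an edge or leg factor with weights $k,l$ at its ends is at most $C^{1+k+l}$;
\item the sizes of the vertices of a contributing graph add up to at most $C$ times the size of the index.
\end{enumerate}
Then the family is tame.
\end{lem}

\begin{proof}
By (3), each graph has at most $C^{\mathrm{size}}$ decorations. So it suffices to bound $\sum_\Gamma|\Aut\Gamma|^{-1}\prod_i(2g_i+n_i)!$ over undecorated graphs with $v$ vertices and $e$ edges, where $v,e=O(\mathrm{size})$. This sum is at most
\[ \frac{(2e+n)!}{2^e\,e!\,v!}\sum_{(g_i,n_i)}\prod_{i=1}^v\frac{(2g_i+n_i)!}{n_i!}. \]
Here $\sum n_i=2e+n$ and $\sum g_i=g-b$, where $b=e-v+1$. There are at most $C^{\mathrm{size}}$ terms, and each product is at most $2^{2g+2e+n}(2g-2b)!$. Since $2e+n=e+(v-1)+(b+n)$, the prefactor is at most $3^{2e+n}(b+n)!$. Finally, $(2g-2b)!\,(b+n)!\le(2g+n)!$.
\end{proof}

The degeneration formula~\cite{li} is a graph sum satisfying (2) and (3). Indeed, an edge contributes its contact order times an entry of the inverse Poincar\'e pairing, and the contact orders add up to $O(|\beta|)$. Hence gluing tame relative invariants produces tame invariants.

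\subsection{Fano varieties}

\begin{lem}\label{lem:fano}
Let $M$ be $\P^1$, $\P^3$, $\Bl_\pt\P^2$ or $\Bl_\pt\P^3$. The invariants $\langle\sigma_{k_1}(\gamma_1)\cdots\sigma_{k_n}(\gamma_n)\rangle^M_{g,\beta}$ with $n\ge1$ are tame.
\end{lem}

\begin{proof}
Aggarwal~\cite[Proposition 1.2]{aggarwal} proved that
\[ \int_{\Mbar_{g,n}}\prod_i\psi_i^{k_i}\le\Bigl(\frac32\Bigr)^{n-1}\frac{(6g-5+2n)!!}{24^g\,g!\prod_i(2k_i+1)!!}. \]
Hence the numbers $\int\prod_ik_i!\,\psi_i^{k_i}$ are tame.

Choose a small closed ball of Novikov parameters on which quantum multiplication by $c_1(M)$ has distinct eigenvalues. For the two blow-ups, which are $\P^1$-bundles, this happens when the parameter of the base is small. Let $\mu$ be the grading operator. Up to signs, homogeneity gives the recursions
\[ [c_1\star,R_{m+1}]=(m+\mu)R_m,\qquad mS_m+[\mu,S_m]=(c_1\star)S_{m-1}-S_{m-1}(c_1\cup) \]
for the $R$-matrix and the fundamental solution. They imply $\|R_m\|\le C^{m+1}m!$ and $\|S_m\|\le C^{m+1}/m!$ on the ball.

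By~\cite{givental,teleman}, the ancestor invariants are graph sums whose vertices are $\psi$-integrals. We regard the translation leaves as univalent vertices. The coefficient of $\psi^k\psi'^l$ on an edge is at most $C^{k+l+1}k!\,l!$, and the coefficient of $\psi^k$ on a leaf is at most $C^kk!$. On a leg we use $k!\,m!\le(k+m)!$. Leaves are divisible by $\psi^2$, so the number of edges and leaves and the total power of $\psi$ are $O(g+n)$. By Lemma~\ref{lem:graph}, the ancestor invariants multiplied by $\prod k_i!$ are tame.

Descendants are obtained from ancestors by $\psi^k\mapsto\sum_m\bar\psi^{k-m}S_m$~\cite{givental}. This preserves the bound because $k!\le2^km!\,(k-m)!$. The genus zero invariants with $n\le2$ are coefficients of $S$ or of $(S^*(z)S(w)-1)/(z+w)$, and they satisfy it too. Finally, since $M$ is Fano, each correlator is a polynomial of degree $O(g+n+\sum k_i)$ in the Novikov parameters. A bound on the ball therefore bounds its coefficients, at the cost of a factor $C^{\mathrm{size}}$.
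\end{proof}

\subsection{Curves and local curves}

For a partition $\nu$, let
\[ p_k(\nu)=\sum_i\bigl[(\nu_i-i+\tfrac12)^k-(-i+\tfrac12)^k\bigr]. \]
We use the GW/Hurwitz correspondence of Okounkov-Pandharipande~\cite{op}. After components of degree zero are removed, the disconnected stationary invariants of a curve are given by Burnside's character formula, with a factor $p_k/k$ for each insertion $\sigma_k(\pt)$. The connected invariants of positive degree are counts of covers weighted by completion coefficients, and these weights are nonnegative. For $(\P^1,\infty)$ one has $\langle\sigma_k(\pt)\,|\,k\rangle_0=1/k$.

\begin{lem}\label{lem:stationary}
For a fixed curve with a fixed set of relative points, the invariants of positive degree with insertions $\sigma_{k_i}(\pt)$ are tame.
\end{lem}

\begin{proof}
First let the curve be $\P^1$. Consider the absolute invariant with one extra insertion $\sigma_{\mu_j}(\pt)$ for each contact order $\mu_j$. Degenerate $\P^1$ so that it has one tail at each relative point, and move the extra insertions to the corresponding tails. All terms of the degeneration formula are nonnegative, and one of them is the given relative invariant. So Lemma~\ref{lem:fano} bounds it. A curve of higher genus degenerates to a union of rational curves.
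\end{proof}

\begin{lem}\label{lem:localcurve}
Let $\Sigma$ be a smooth curve of genus $h$. Let $\mathcal N=L_1\oplus L_2$ be a sum of line bundles on which $\C^*$ acts with weights $1$ and $-1$. With the equivariant parameter set to $1$, the invariants of $\Sigma$ with insertions $\sigma_{k_i}(\pt)$, twisted by $e(-R\pi_*f^*\mathcal N)$, are tame in positive degree. The same holds in degree zero if $n\geq1$.
\end{lem}

\begin{proof}
In degree zero only $n=1$ contributes. By Mumford's relation the invariant is $\pm(2g-2)!\int_{\Mbar_{g,1}}\lambda_g\psi^{2g-2}$ or zero, and this Hodge integral is at most $1$.

The logarithm of
\[ \sum_\nu v^{|\nu|}\Bigl(\frac{\dim\nu}{|\nu|!}\Bigr)^{2-2h}\exp\Bigl(\sum_ks_ku^{k-1}\frac{p_k(\nu)}k\Bigr) \]
generates the untwisted invariants of degree $m>0$, with weight $v^mu^{2g-2-m(2h-2)}$. Degenerate $\Sigma$ so that the degrees of $L_1$ and $L_2$ are carried by rational tails without insertions. By Bryan-Pandharipande~\cite[\S7]{bp}, such tails act diagonally in the basis of characters. After $u,v,s_k$ are rescaled by roots of unity, they multiply the term $\nu$ by
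\[ \Theta(\nu)=\exp\Bigl(c\,up_2(\nu)+c'\sum_{\square\in\nu}\log\frac{\sinh(uh_\square/2)}{uh_\square/2}\Bigr). \]
Here $h_\square$ is the hook length, and the constants $c,c'$ depend only on the degrees of the $L_i$.

Put $\varsigma=2\sinh(w/2)$ and $e_\nu(w)=\varsigma^{-1}+\sum_kp_k(\nu)w^k/k!$. The standard identity
\[ \sum_\square2\cosh(h_\square w)=-e_\nu(w)e_\nu(-w)-\varsigma^{-2} \]
shows that, apart from $c\,up_2$, the terms of $\log\Theta$ are of two kinds:
\begin{itemize}
\item $u^{2j}p_ap_b$ with $a+b=2j$, with coefficient at most $C^j$;
\item $u^{2j}p_a$ with $j\geq1$ and $2j+1-a=2g'\ge0$, with coefficient at most $C^j(2g')!$.
\end{itemize}
Thus the twisted invariants are graph sums of untwisted invariants, bivalent vertices of genus $0$, and univalent vertices of genus $g'$. All of these are tame. Every term of $\log\Theta$ carries a positive power of $u$, and the total power of $u$ is at most $2g+2m$. This gives condition (3) of Lemma~\ref{lem:graph}.
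\end{proof}

\section{Degeneration along a K3 surface}\label{sec:k3}

In this section, $S$ is a smooth quartic surface. We express the invariants of $Z$ through those of $\P^3$ and of curves. The strategy is that of Maulik-Pandharipande~\cite{mp}. We cut only along $S$, which keeps the number of steps bounded.

\subsection{Vanishing for $\P^1$-bundles}

\begin{lem}\label{lem:k3}
Consider maps to $\P(N\oplus\cO)\to S$ relative to one or both sections, or to the corresponding rubber. The virtual class vanishes if the curve class has nonzero image in $S$. For connected curves in a fiber class, it is the fiberwise virtual class multiplied by $c_2(S)^g$.
\end{lem}

\begin{proof}
The pullback of the holomorphic symplectic form of $S$ defines a cosection. The kernel of this form is the vertical tangent bundle, so the cosection is surjective at every map whose projection to $S$ is nonconstant. The vanishing follows from~\cite{kl}. In a fiber class, the obstruction theory differs from the fiberwise one by $\E^\vee\boxtimes T_S$. Since $c_1(S)=0$, Mumford's relation gives $e(\E^\vee\boxtimes T_S)=c_2(S)^g$.
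\end{proof}

\subsection{Projective space relative to a quartic}

Degenerating $\P^3$ to the normal cone of $S$ expresses absolute invariants through relative ones. We need to invert this relation without losing tameness.

\begin{defn}
For nonempty tuples $k=(k_1,\dots,k_n)$ and $\mu=(\mu_1,\dots,\mu_\ell)$ of positive integers, put
\[ a=|k|-|\mu|-(2g-2+n+\ell). \]
A \emph{kernel} is a family of numbers $K_g(k|\mu)$, symmetric in $k$ and in $\mu$, which vanishes for $a<0$ and satisfies $K_0(j|j)=1$ for all $j\geq1$. Its operator sends a function $\phi$ of variables $x_j$ to
\[ \exp\Bigl(\sum\frac{\hbar^{g-1}}{n!\,\ell!}K_g(k|\mu)\prod_is_{k_i}\prod_j\hbar\partial_{x_{\mu_j}}\Bigr)\phi\,\Big|_{x=0}. \]
\end{defn}

Composition of operators corresponds to a sum over connected bipartite graphs, and $a$ is additive over the vertices. We have $|\mu|<|k|$ for every term other than $K_0(j|j)$. Hence the kernels form a group.

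Call a kernel \emph{tame} if its terms with $a+2g\le2$ form a tame family. These terms of a composition involve only such terms of the factors. Moreover, the weights of the edges add up to at most $|k|$. By Lemma~\ref{lem:graph}, a composition of two tame kernels is tame.

From now on, $K$ denotes the kernel
\[ K_g(k|\mu)=\prod_j\mu_j\cdot\bigl\langle\sigma_{k_1}([0])\cdots\sigma_{k_n}([0])\,\big|\,\mu\bigr\rangle_g \]
formed from the equivariant invariants of $(\P^1,\infty)$. Such an invariant has degree $a$ in the tangent weight at $0$, and we set this weight to $1$.

\begin{lem}\label{lem:cap}
The kernel $K$ is tame.
\end{lem}

\begin{proof}
The terms with $a=0$ are covered by Lemma~\ref{lem:stationary}. This leaves $g=0$ and $a\in\{1,2\}$. Such a term is a fiber class invariant of $M=\Bl_\pt\P^{a+1}\to\P^a$, relative to the exceptional divisor $D_\infty$. The class $[0]$ becomes the hyperplane class $D_0$.

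On the smooth stack of genus zero stable maps to the fibers of $M$, the classes $\ev_j^*D_0$ and $\ev_j^*(D_0-D_\infty)$ are nef. So is $\psi_j+2\ev_j^*D_0$, by the Hodge index theorem on the total space of a one-parameter family. As in~\cite{gathmann}, we reach the image of the relative moduli space by raising the contact orders one at a time. The step from order $i$ to order $i+1$ at the $j$-th point passes to a component of an effective divisor of class $i\psi_j+\ev_j^*D_\infty$. This class differs from the nef class $i\psi_j+(2i+1)\ev_j^*D_0$ by minus a nef class.

Write each $\psi$ in the insertions as $(\psi+2\ev^*D_0)-2\ev^*D_0$. It follows that the relative invariant is bounded in absolute value by the absolute integral of
\[ \prod_{i=1}^n(k_i-1)!\,(\psi_i+4\ev_i^*D_0)^{k_i-1}\ev_i^*D_0\cdot\prod_{j=1}^\ell\prod_{i<\mu_j}\bigl(i\psi_{n+j}+(2i+1)\ev_{n+j}^*D_0\bigr). \]
Since $D_0^4=0$, the factor of degree $m$ at a marked point is a sum of at most four terms $\psi^{m-r}\ev^*D_0^r$, with coefficients at most $C^m(m-r)!$. Now apply Lemma~\ref{lem:fano}.
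\end{proof}

\begin{lem}\label{lem:inverse}
The kernel $K^{-1}$ is tame.
\end{lem}

\begin{proof}
Let $K^\circ$ be the part of $K$ with $a=0$. We first show that $L=(K^\circ)^{-1}$ is tame. Let
\[ \Ch_\mu(\nu)=\frac{|\nu|!}{(|\nu|-|\mu|)!}\,\frac{\chi^\nu(\mu,1,\dots,1)}{\dim\nu} \]
be the normalized character. By the GW/Hurwitz correspondence and the orthogonality of characters, the disconnected form of $K^\circ$ expands $\prod_i(p_{k_i}/k_i)$ in the functions $\Ch_\mu/\prod_j\mu_j$. Define polynomials $\kappa_k$ in $p_1,p_2,\dots$ by
\[ 1+\sum_k\frac{x_{k_1}\cdots x_{k_n}}{n!}\Ch_k=\exp\Bigl(\sum_k\frac{x_{k_1}\cdots x_{k_n}}{n!}\kappa_k\Bigr). \]
Then
\[ L_g(k|\mu)=\frac{\prod_j\mu_j}{\prod_ik_i}\,\frac{\partial^\ell\kappa_k}{\partial p_{\mu_1}\cdots\partial p_{\mu_\ell}}\Big|_{p=0},\qquad\text{where }\sum_j(\mu_j+1)=|k|-n+2-2g. \]

Do\l\k{e}ga-F\'eray-\'Sniady~\cite{dfs} express $\pm\kappa_k$ as a polynomial in the free cumulants $\mathsf R_2,\mathsf R_3,\dots$. The coefficient of $\prod_i\mathsf R_i^{s_i}$ counts certain transitive factorizations $\pi_1\pi_2$ of a fixed permutation of type $k$, together with a coloring of the cycles of $\pi_2$ in which color $i$ is used $s_i$ times. The permutations $\pi_1$ and $\pi_2$ have $\sum_iis_i$ cycles in total. Such a factorization is a bipartite map with $|k|$ edges, and its genus $g'$ satisfies $\sum_iis_i=|k|-n+2-2g'$.

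By~\cite{io}, $\mathsf R_i$ has weighted degree at most $i$ when $p_j$ has degree $j+1$, and
\[ \mathsf R_i=-\frac1{i-1}[w^{-1}]\Bigl(w\,\frac{\Phi(w+\frac12)}{\Phi(w-\frac12)}\Bigr)^{i-1},\qquad\log\Phi(w)=\sum_j\frac{p_j}{jw^j}. \]
The degree bound shows that only maps with $g'\le g$ contribute to $L_g$. Cauchy's estimate on $|w|=2$, $|p_j|\le1$ shows that the coefficients of $\mathsf R_i$ have absolute sum at most $C^i$.

There are at most $C^{|k|}$ rooted maps of genus at most $1$ with $|k|$ edges~\cite{bc}. Each gives at most $n!\prod_ik_i$ factorizations, and each factorization has at most $4^{|k|}$ colorings. Therefore $|L_g(k|\mu)|\le C^{|k|}n!\,\ell!$ for $g\le1$, and $L$ is tame.

The tame kernel $K_1=LK$ differs from the identity only in terms with $a\ge1$. Let $K_1'$ be obtained from $K_1$ by multiplying each term by $(-1)^a$. Then $K_2=K_1'K_1$ differs from the identity only in terms with $a\ge2$. Let $K_2'$ be obtained from $K_2$ by changing the sign of those terms. The tame kernel $K_2'K_1'L$ agrees with $K^{-1}$ in all terms with $a\le2$.
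\end{proof}

\begin{cor}\label{cor:p3}
The primary relative invariants of $(\P^3,S)$, with arbitrary classes of $H^*(S)$ at the contact points, are tame.
\end{cor}

\begin{proof}
Let $\iota\colon S\to\P^3$ be the inclusion, and let $N$ be its normal bundle. A kernel acts on variables with values in $H^*(S)$ through the maps
\[ \gamma_1\otimes\cdots\otimes\gamma_n\longmapsto K_g(k|\mu)\,\delta_*\bigl(\gamma_1\cdots\gamma_n\,c_1(N)^ac_2(S)^g\bigr), \]
where $\delta\colon S\to S^\ell$ is the diagonal. This is compatible with composition, because each loop of a graph contributes the Euler class $c_2(S)$. Only terms with $a+2g\le2$ survive.

Degenerate $\P^3$ to the normal cone of $S$, and move the insertions $\sigma_k(\iota_*\gamma)$ to the zero section of the bubble. By Lemma~\ref{lem:k3}, the components in the bubble which carry insertions are given by $K$. The condition $a\ge0$ shows that the only component without insertions is a simple fiber. Hence the positive degree descendants of $\P^3$ are obtained by applying $K$ to
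\[ U_{g,d}(\mu,\gamma)=\frac1{m!}\bigl\langle(\mu_1,\gamma_1),\dots,(\mu_\ell,\gamma_\ell),(1,1)^m\bigr\rangle^{\P^3/S}_{g,d},\qquad m=4d-|\mu|. \]
So $U$ is obtained by applying $K^{-1}$ to these descendants. It is tame by Lemmas~\ref{lem:graph},~\ref{lem:fano} and~\ref{lem:inverse}. The invariants in the statement are its terms with $m=0$.
\end{proof}

\subsection{Blowing up a curve}

Let $\Sigma\subset S$ be a smooth connected curve. Let $T_\Sigma$ be the blowup of a bundle $\P(N\oplus\cO)\to S$ along the copy of $\Sigma$ in one of the two sections. We consider $T_\Sigma$ relative to the proper transforms of both sections.

\begin{lem}\label{lem:tube}
The primary relative invariants of $T_\Sigma$ in nonzero curve classes are tame.
\end{lem}

\begin{proof}
With $\ell$ contact points, the virtual dimension is $\ell$. We localize with respect to the fiberwise $\C^*$-action~\cite{grabervakil}. Besides the relative divisors, the fixed locus consists of the curve $\Sigma'\cong\Sigma$ of nodes of the reducible fibers. Its normal bundle $\mathcal N$ has weights $\pm1$.

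By Lemma~\ref{lem:k3}, we may discard the fixed maps which have a rubber component with nonconstant projection to $S$. The projection of any other fixed map has image $\Sigma$ or a point. So the pushforward of the virtual class to $S^\ell$ is supported on the union of $\Sigma^\ell$ and the diagonal. A curve lying over a point outside $\Sigma$ has $\ell\ge2$. By dimension, the pushforward is therefore
\[ \alpha\,[\Sigma^\ell]+\alpha'\,\delta_*[S], \]
where $\alpha'=0$ unless $\ell=2$. We may compute $\alpha'$ over $S\setminus\Sigma$. By Lemma~\ref{lem:k3}, it is $1/\mu$ for a totally ramified rational cover of degree $\mu$ of a fiber, and it is zero otherwise.

To compute $\alpha$, constrain the $j$-th contact point to a general hyperplane section $H_j$, and keep the fixed loci lying over $\Sigma$. The contact points now lie over distinct points of $\Sigma$. So each connected rubber component carries exactly one of them, and no fiber joins the two relative divisors.

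Suppose that a connected rubber component has genus $g'$ and meets $e$ edges. Its position in $S$ is subject to $e$ conditions of lying on $\Sigma$, to $H_j$, and to $c_2(S)^{g'}$. The contribution vanishes if $e+1+2g'>2$. The only remaining components are trivial cylinders, and by stability there is then no rubber. We are left with a single vertex on $\Sigma'$, of some degree $m$, and $\ell$ edges. Thus
\[ \alpha\,(H\cdot\Sigma)^\ell=\prod_{j=1}^\ell e(\mu_j)\int_{[\Mbar_{g,\ell}(\Sigma,m)]^\vir}e(-R\pi_*f^*\mathcal N)\prod_{j=1}^\ell\frac{\ev_j^*H}{\pm1/\mu_j-\psi_j}, \]
with the usual convention for unstable vertices.

Each edge lies over a fixed point of $\Sigma$, so its factor $e(\mu)$ is a pure weight. Up to a power of $\mu$, it is a ratio of products in which each weight $\pm i/\mu$ with $1\le i\le\mu$ occurs at most twice. Hence $|e(\mu)|\le C^\mu$. We conclude from Lemma~\ref{lem:localcurve} and the estimate $\sum_k\mu^{k+1}C^k/k!\le\mu e^{C\mu}$.
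\end{proof}

\subsection{The factorial bound}\label{sub:factorial}

\begin{proof}[Proof of Theorem~\ref{thm:factorial}]
For $d=0$, the bound follows from the formula for $N_{g,0}$ in terms of Bernoulli numbers. Assume that $d>0$.

Let $M\subset\P^4\times\P^4$ be a general intersection of four divisors of type $(1,1)$, and let $Z'\subset M$ be cut out by a fifth. The first projection makes $Z'$ a small resolution of a nodal determinantal quintic. By Li-Ruan~\cite{liruan},
\[ N_{g,d}=\sum_{d'}N_{g,(d,d')}(Z'). \]
The transposed matrix defines the flop of $Z'$, on which $4H_1-H_2$ is nef. By flop invariance~\cite{liruan}, only $0\le d'\le4d$ can contribute. It therefore suffices to show that the invariants of $Z'$ are tame.

Degenerate the fifth divisor to a sum of divisors of types $(1,0)$ and $(0,1)$. These cut out threefolds $M_1,M_2\subset M$. Each $M_i$ is the blowup of $\P^3$ along the smooth degeneracy curve $\Sigma_i$ of a $4\times5$ matrix of linear forms. The K3 surface $S=M_1\cap M_2$ maps isomorphically to a quartic containing $\Sigma_i$. The total space of the pencil is singular along a smooth curve $\Sigma_3\subset S$. Blowing up $M_2$ gives a smooth total space with central fiber $M_1\cup_S\Bl_{\Sigma_3}M_2$.

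Now degenerate to the normal cone of $S$ three times, and let each $\Sigma_i$ move into the bubble. The invariants of $Z'$ are thereby glued from those of two copies of $(\P^3,S)$ and those of $T_{\Sigma_1}$, $T_{\Sigma_2}$ and $T_{\Sigma_3}$. These are tame by Corollary~\ref{cor:p3} and Lemma~\ref{lem:tube}.
\end{proof}

\section{The mirror map on the closed disc}\label{sec:mirror}

\subsection{An inequality on the branch cut}

The multiplication formula gives
\[ a(s)=\prod_{j=1}^4\frac{\Gamma(s+j/5)}{\Gamma(j/5)\,\Gamma(s+1)}. \]
Thus $a(s)=\int_0^1u^s\,d\nu(u)$, where $\nu$ is the law of a product of four independent beta variables. Writing $w=-I_1$, we obtain
\[ I_0=\int\frac{d\nu(u)}{1-uz},\qquad w=\int\frac{\log(uz)}{uz-1}\,d\nu(u). \]
So $I_0$ is holomorphic on $\C\setminus[1,\infty)$. It has no zeros there, because it is positive for $z<1$ and $\Im I_0$ has the sign of $\Im z$. The period $w$ is holomorphic on $\C\setminus(-\infty,0]$ and positive on $(0,\infty)$.

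Stirling's formula gives $a(n)\le\sqrt5/(4\pi^2n^2)$, so $I_0(1)\le1+\sqrt5/24$. Also $w(1)\ge-a'(0)=5\log5$. Therefore
\begin{equation}\label{eqn:tc}
t_c=w(1)/I_0(1)>7.3.
\end{equation}

\begin{lem}\label{lem:cut}
On both sides of the cut $(1,\infty)$, we have $\Re I_0>w/t_c$. Consequently $\Re t<t_c$ there. Moreover, $Q$ has a limit as $z\to\infty$, and this limit satisfies $|Q|>Q_c$.
\end{lem}

\begin{proof}
For $5\nmid m$, put $\phi_m=\pi m/5$ and $\mathsf p_m=5^m\Gamma(m/5)^5/\Gamma(m)$. The residue of $a(s)$ at $s=-m/5$ is
\[ r_m=\frac{(-1)^{m-1}\sin^5\phi_m}{5\pi^5}\,\mathsf p_m. \]
For $|z|>1$ in the closed upper half-plane, the Mellin-Barnes formulae are
\[ I_0=\pi\sum_mr_m(\cot\phi_m+i)z^{-m/5},\qquad w=\pi^2\sum_m\frac{r_m}{\sin^2\phi_m}z^{-m/5}. \]
They give $t\to\pi\cot\phi_1-\pi i$ as $z\to\infty$. Since $\pi\cot\phi_1<4.4$, this proves the last assertion.

For $\theta\ge0$, let $G(\theta)$ be the value of $5\pi^4(\Re I_0-w/t_c)$ at $z=e^\theta$. Then $G(0)=0$ and
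\[ G(\theta)=\sum_m\mathsf p_me_me^{-m\theta/5},\qquad e_m=(-1)^{m-1}\sin^3\phi_m\Bigl(\frac{\sin2\phi_m}2-\frac\pi{t_c}\Bigr). \]
The sequence $e_m$ has period $5$. With $v=e^{-\sigma/5}$, put
\[ h(\sigma)=\sum_me_mv^m=\frac{v\,(e_1+e_2v+e_3v^2+e_4v^3)}{1-v^5}. \]
We have $e_1>0$ by~\eqref{eqn:tc}. We also have $e_4>0$ and $e_1+e_2+e_3+e_4=-\frac5{16}$. So the cubic has a root in $(1,\infty)$ and exactly one root in $(0,1)$. Hence there is $\sigma_0>0$ such that $h<0$ on $(0,\sigma_0)$ and $h>0$ on $(\sigma_0,\infty)$.

For $0<b<1$, let $\mathsf F_b(\sigma)={}_2F_1(b,1-b;1;1-e^{-\sigma})$. Its Laplace transform is $\Gamma(s)^2/(\Gamma(s+b)\Gamma(s+1-b))$. By the multiplication formula, $\mathsf p_m$ is the Laplace transform at $s=m/5$ of the convolution $\mathsf n=4\pi^2\sqrt5\,\mathsf F_{1/5}*\mathsf F_{2/5}$. Extending $\mathsf n$ by zero, we get
\[ G(\theta)=\int_0^\infty\mathsf n(\sigma-\theta)h(\sigma)\,d\sigma. \]

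We claim that $\mathsf F_b$ is log-concave. Put $c=b(1-b)$ and $r=\mathsf F_b'/\mathsf F_b>0$. The hypergeometric equation reads
\[ (e^\sigma-1)(r'+r^2)+r=c, \]
and it gives $r'(0)=-c^2/2<0$. At a first zero of $r'$ we would have $r''\ge0$. But differentiating the equation there gives $(e^\sigma-1)r''=-e^\sigma r^2<0$. This proves the claim.

A convolution of log-concave functions is log-concave. So for $\theta>0$, the nonconstant function $\ell(\sigma)=\mathsf n(\sigma-\theta)/\mathsf n(\sigma)$ is nondecreasing. Therefore
\[ G(\theta)=G(\theta)-\ell(\sigma_0)G(0)=\int_0^\infty\bigl(\ell(\sigma)-\ell(\sigma_0)\bigr)\mathsf n(\sigma)h(\sigma)\,d\sigma>0. \]
This says that $\Re(1/t)>1/t_c$, which implies $\Re t<t_c$.
\end{proof}

\subsection{The inverse mirror map}

Let $\mathbb D=\{|Q|\le Q_c\}\setminus\{Q_c\}$.

\begin{lem}\label{lem:disc}
The inverse mirror map $z(Q)$ extends holomorphically to a neighborhood of $\mathbb D$, with values in $\C\setminus[1,\infty)$. The functions $I_0$ and $I_{11}$ have no zeros on $\mathbb D$, and $z\to1$ as $Q\to Q_c$ in $\mathbb D$.
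\end{lem}

\begin{proof}
The function $Q(z)$ is holomorphic on the cut plane, and its only zero is a simple zero at $z=0$. By Lemma~\ref{lem:cut}, it extends continuously to the boundary, and the image of the boundary avoids the connected set $\mathbb D$. By the argument principle, each value in $\mathbb D$ is taken exactly once, with multiplicity one. This gives the extension and shows that $I_{11}=D\log Q\ne0$.

The only boundary point with $Q=Q_c$ is $z=1$. An interior point with $Q=Q_c$ would produce a second preimage for real values slightly less than $Q_c$, since these are already taken just to the left of $z=1$. The last assertion follows by compactness.
\end{proof}

\begin{lem}\label{lem:local}
Put $s=t-t_c$, $L=\log(1/|s|)$ and $p(s)=sV'/V$. As $s\to0$ with $\Re s\ge0$,
\[ V=\frac{16\pi^4s}{t_cL}(1+o(1)),\qquad p=1+O(L^{-1}),\qquad sp'=O(L^{-1}). \]
In particular, $V'\to0$ and $E\to1$.
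\end{lem}

\begin{proof}
Since $w$ is holomorphic at $\Delta=0$, both $s$ and $V/\Delta$ are holomorphic functions of $\Delta$ and $\Delta\log\Delta$. Their leading terms give
\[ s=\frac{\sqrt5\,t_c}{4\pi^2I_0(1)}\,\Delta\log\frac1\Delta+O(\Delta),\qquad V=\frac{4\pi^2\sqrt5}{I_0(1)}\,\Delta\bigl(1+O(\Delta\log\Delta)\bigr). \]
The estimates follow by applying $\Delta\partial_\Delta$ once and twice to $\log s$ and $\log V$.
\end{proof}

\section{The conifold point in the large radius frame}\label{sec:conifold}

From now on we take $\omega_0=w/w(1)$. With this choice, the conifold and large radius frames have one period in common.

\subsection{Propagation of the factorial bound}

\begin{lem}\label{lem:propagate}
On each compact subset of $\mathbb D$ we have $|F_g|\le C^g(2g)!$ for $g\ge2$. On a fixed disc around $\tau=0$ we have $|R_g|\le C^g(2g)!$.
\end{lem}

\begin{proof}
Call a series in $\hbar,x,y$ tame on a set if its coefficients of $\hbar^{g-1}x^my^n/(m!\,n!)$ are bounded there by $C^{1+g+m+n}(2g+m+n)!$. The maps $\phi\mapsto\log(e^{\pm\hbar\cE}e^\phi)$ are sums over stable graphs. By Lemma~\ref{lem:graph}, they preserve tameness on any set where the $\cE_i$ are bounded.

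By Theorem~\ref{thm:factorial}, $\tilde P$ is tame on a small disc around $q=0$. So $f$ is tame on a disc around $X=0$. By the degree bound in Theorem~\ref{thm:feynman}, $f$ is tame on every bounded subset of the $X$-plane. Now invert the Feynman rule. Together with Lemma~\ref{lem:disc}, this gives the first assertion. In the conifold frame, it gives $|F^c_g|\le C^g(2g)!$ on a small circle around $\tau=0$. The same bound then holds for $R_g$ on this circle. It holds inside by Theorem~\ref{thm:gap} and the maximum principle.
\end{proof}

\subsection{Comparison of the two frames}

It is expected that a change of frame acts by a Fourier transform~\cite{abk}. We need the following form of this statement. For a formal variable $\lambda$, define
\[ W(u)=\sum_{g\geq0}\lambda^{2g-2}W_g(u),\qquad W_g(u)=(5\tau^2)^{g-1}F_g^c\bigl(\tau(1+u)\bigr). \]
Here we remove the terms of order less than $3$ in $u$ from $W_0$, and the constant term from $W_1$. Write $\langle\phi\rangle=e^{\delta\lambda^2\partial_u^2/2}\phi\,|_{u=0}$.

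\begin{lem}\label{lem:fourier}
Let $\delta=(V-tV')/(16\pi^4)$, and write $\log\langle e^W\rangle=\sum_{g\ge2}a_g\lambda^{2g-2}$. Then $F_g=a_g\,(4\pi^2/V)^{2g-2}$ near $Q_c$ in $\mathbb D$.
\end{lem}

\begin{proof}
Both $\varpi=I_0$ and $\varpi=I_1$ satisfy
\[ D^2\varpi=\cE_1D\varpi-\cE_2\varpi,\qquad\bigl(D^3+XD^2+\tfrac25XD\bigr)\varpi=\cE_2D\varpi-\cE_3\varpi. \]
For $I_0$, these are the definitions of $\cE_2$ and $\cE_3$. For $I_1$, they then reduce to the definition of $\cE_1$ and to~\eqref{eqn:yy}. Since $w$ is proportional both to $I_1$ and to $I_0^c$, it satisfies these equations with the $\cE_i$ and also with the $\cE_i^c$. Subtracting, and using $Dw/w=B^c$, we find
\[ \cE-\cE^c=\tfrac12\delta_1(\partial_x+B^c\partial_y)^2,\qquad\delta_1=\cE_1-\cE_1^c. \]

The series $f$ is the same in the two frames. Hence $e^{\tilde P}=e^{-\hbar(\cE-\cE^c)}e^{\tilde P^c}$, and to evaluate this at the origin we may restrict to the line $y=B^cx$. On this line,
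\[ \tilde P^c=P^c(x,0)=W(u),\qquad\text{where }u=x\,\frac{D\tau}\tau\text{ and }\lambda^2=\frac{\hbar Y}{\omega_1^2}. \]
Therefore $P_{g,0}=a_g(Y/\omega_1^2)^{g-1}$, which is the asserted formula, provided that
\[ \delta=-\delta_1\Bigl(\frac{D\tau}\tau\Bigr)^2\frac{\omega_1^2}Y. \]

It remains to evaluate this expression. We have $\delta_1=D\log\bigl(I_0^2\,Dt/(\omega_0^2\,D\tau)\bigr)$. The ratio $I_0/\omega_0$ is proportional to $1/t$, and $\tau$ is proportional to $V/t$. So
\[ \delta_1=-\frac{tV''\,Dt}{tV'-V},\qquad\frac{D\tau}\tau=\frac{(tV'-V)\,Dt}{tV},\qquad\omega_1^2=\frac{I_0^2V^2}{80\pi^4}. \]
Substituting these and~\eqref{eqn:yukawa} gives $\delta=(V-tV')/(16\pi^4)$.
\end{proof}

\subsection{Large order behavior}\label{sub:largeorder}

The next lemma is a variant of Bender's method for factorially divergent series~\cite{bender}.

\begin{lem}\label{lem:largeorder}
Let $W_g$ be holomorphic functions on $|u|\le\frac12$. Suppose that $W_0=O(u^3)$ and $W_1=O(u)$ are bounded by a constant $C_0$, and that
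\[ |W_g(u)-c_g(1+u)^{2-2g}|\le9^{1-g}c_g\qquad(g\ge2). \]
Let $|\delta|\le1$, and define $a_g$ by $\log\langle e^W\rangle=\sum a_g\lambda^{2g-2}$. Then $a_g/c_g$ is bounded, and $a_g/c_g-e^{2\pi^2\delta}\to0$ as $g\to\infty$. For fixed $C_0$, both statements are uniform in $W$ and $\delta$.
\end{lem}

\begin{proof}
Put $b_0=1$ and $b_k=c_{k+1}$. Then $b_k\sim(2k)!/(2\pi^2(2\pi)^{2k})$, and so
\begin{equation}\label{eqn:ratio}
b_{K-j}\le C\,(C/K)^{2j}\,b_K\qquad(0\le j\le K).
\end{equation}
Induction on $r$ shows that the sum of $\prod_i(2k_i)!$ over $k_1+\dots+k_r=k$ with all $k_i\ge1$ is at most $C^r(2k-2r+2)!$. This has the following consequence.
\begin{itemize}
\item[($*$)] If $\phi=\sum_{k\ge1}\phi_k\lambda^{2k}$ and $\phi_k=O(\theta^kb_k)$, then the coefficients of $\lambda^{2k}$ in $e^\phi$ and in $\log(1+\phi)$ are $\phi_k+O(\theta^kb_k/k^2)$.
\end{itemize}

Write $\exp\bigl(\sum_{g\ge2}\lambda^{2g-2}W_g\bigr)=\sum_{k\geq0}G_k(u)\lambda^{2k}$. Applying ($*$) with $\theta=|1+u|^{-2}$ gives
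\begin{equation}\label{eqn:Gk}
G_k(u)=b_k(1+u)^{-2k}\bigl(1+O(k^{-2})\bigr)\qquad(k\ge1,\ |u|\le\tfrac12).
\end{equation}
Let $k\le K$ and $n\le2K$. Cauchy's estimate on $|u|=n/(4K)$ gives
\[ |[u^n]G_k|\le C\,b_k\,(CK)^n/n!. \]

Next, let $m_{n,j}$ be the coefficient of $\lambda^{2j}$ in $\langle u^ne^{W_0/\lambda^2+W_1}\rangle$. The term containing $W_0^r/r!$ uses the moment $\langle u^{2j+2r}\rangle=(2j+2r-1)!!\,(\delta\lambda^2)^{j+r}$. It vanishes unless $r\le2j-n$. Therefore $m_{n,j}=0$ for $n>2j$, and
\[ |m_{n,j}|\le C^{j+1}j!,\qquad m_{2j,j}=(2j-1)!!\,\delta^j. \]

The coefficient of $\lambda^{2K}$ in $\langle e^W\rangle$ is
\[ z_K=\sum_{j=0}^K\sum_{n=0}^{2j}m_{n,j}\,[u^n]G_{K-j}. \]
By~\eqref{eqn:ratio}, the term $(j,n)$ divided by $b_K$ is at most $C^{j+1}j!\,K^{n-2j}/n!$. Since $2j\le2K$, this is at most $C^{j+1}/j!$, which is summable over $(j,n)$ and independent of $K$.

Now fix $(j,n)$ and let $K\to\infty$. The term divided by $b_K$ tends to $0$ if $n<2j$. If $n=2j$, then by~\eqref{eqn:Gk} it tends to
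\[ \lim_{K\to\infty}\frac{b_{K-j}}{b_K}\binom{2K-1}{2j}(2j-1)!!\,\delta^j=\frac{(2\pi^2\delta)^j}{j!}. \]
These limits are uniform, so $z_K/b_K-e^{2\pi^2\delta}\to0$ uniformly. Finally, ($*$) gives $a_{K+1}=z_K+O(b_K/K^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:largegenus}]
The formulae for $P_{0,3}$ and $P_{1,1}$ show that $\partial_\tau^3F_0^c$ and $\partial_\tau F_1^c$ have at most simple poles at $\tau=0$. So $W_0$ and $W_1$ are bounded on $|u|\le\frac12$, uniformly for small $\tau$. For $g\ge2$, Theorem~\ref{thm:gap} and Lemma~\ref{lem:propagate} give
\[ |W_g(u)-c_g(1+u)^{2-2g}|=|5\tau^2|^{g-1}\,|R_g(\tau(1+u))|\le(C|\tau|^2)^{g-1}c_g. \]
By Lemma~\ref{lem:local}, $\tau$ and $\delta$ tend to $0$ as $t\to t_c$. So Lemma~\ref{lem:largeorder} applies for small $\rho$, and $e^{2\pi^2\delta}=E(t)$. Together with Lemma~\ref{lem:fourier}, this proves everything except the limit for fixed $g$.

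For fixed $g$, the quantity $a_g$ is a polynomial in $\delta$ with bounded coefficients and constant term $W_g(0)$. Hence $a_g\to c_g$ as $t\to t_c$, while $E\to1$.
\end{proof}

\section{Asymptotics of the invariants}\label{sec:asymptotics}

\subsection{Gromov-Witten invariants}\label{sub:gw}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:local}, we may shrink $\rho$ so that
\[ |V|\le|s|,\qquad|p-1|\le\tfrac18,\qquad|sp'|\le\tfrac18 \]
for $\Re s\ge0$ and $0<|s|\le\rho$. Then $V'/V=p(s)/s$ is strictly decreasing on $(0,\rho]$. For small $\varepsilon$, the point $t_*=t_c+s_*$ exists and satisfies $s_*=kp_*/d\le3\varepsilon\le\rho/4$. Here a star denotes the value at $t_*$.

It suffices to treat sequences $(g,d)$ of two kinds: those with $k\to\infty$, and those with $k$ constant. In the second case, $s_*\to0$. By Lemma~\ref{lem:disc},
\[ N_{g,d}=\frac1{2\pi i}\int_{t_*-\pi i}^{t_*+\pi i}F_g\,e^{dt}\,dt. \]
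Put $M_g=c_g(4\pi^2/V_*)^ke^{dt_*}s_*$. We will see that the integral has order $M_g/\sqrt k$.

On the part of the contour where $|s|\ge\rho$, Lemma~\ref{lem:propagate} gives $|F_g|\le C^kc_g$, with $C$ independent of $\varepsilon$. This part contributes at most $M_g(Cs_*)^k/s_*$. If $\varepsilon$ is small, that is $o(M_g/\sqrt k)$ in both cases.

On the rest of the contour, write $s=s_*(1+iy)$ and
\[ \varphi(y)=\log\bigl(V(t)/V_*\bigr)-ip_*y. \]
Since $ds_*=kp_*$, Theorem~\ref{thm:largegenus} shows that this part contributes
\begin{equation}\label{eqn:central}
\frac{M_g}{2\pi}\int(E+r_g)\,e^{-k\varphi(y)}\,dy.
\end{equation}
We have $\varphi'(y)=ip/(1+iy)-ip_*$. Therefore $\varphi(0)=\varphi'(0)=0$ and
\[ \varphi''(0)=-s_*^2(\log V)''(t_*)=p_*-s_*p'_*\in[\tfrac34,\tfrac54]. \]
By Cauchy's estimate, $\varphi'''$ is uniformly bounded for $|y|\le\frac12$.

The function $p$ is real on the real axis, and $|sp'|\le\frac18$. So $|\Im p|\le|y|/8$ along the contour. Since $\Re\varphi'=(y\Re p-\Im p)/(1+y^2)$, integration gives
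\begin{equation}\label{eqn:dominate}
|e^{-k\varphi(y)}|\le(1+y^2)^{-3k/8}.
\end{equation}
This is integrable because $k\ge2$, and it justifies dominated convergence below.

If $k\to\infty$, substitute $y=v/\sqrt k$. The function $E$ is uniformly continuous, and $r_g\to0$ uniformly. So the integral in~\eqref{eqn:central} is asymptotic to
\[ E(t_*)\sqrt{\frac{2\pi}{k\,\varphi''(0)}}, \]
while $\Gamma^*(k)\to1$.

If $k$ is constant, then $E+r_g\to1$, $\varphi''(0)\to1$ and $\varphi(y)\to\log(1+iy)-iy$. The integral tends to
\[ \int_{-\infty}^\infty\frac{e^{iky}\,dy}{(1+iy)^k}=\frac{2\pi k^{k-1}e^{-k}}{\Gamma(k)}=\frac{\sqrt{2\pi/k}}{\Gamma^*(k)}. \]
In both cases we obtain the stated formula.
\end{proof}

Corollary~\ref{cor:entropy} follows by taking logarithms, since $\log c_g=\log\bigl((2g)!/(2\pi)^{2g}\bigr)+O(\log g)$.

\subsection{Gopakumar-Vafa invariants}\label{sub:gv}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
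Inverting the Gopakumar-Vafa formula gives
\[ n_{g,d}=\sum_{r\mid d}\mu(r)\sum_{h\le g}\alpha_{g,h}\,r^{2h-3}N_{h,d/r},\qquad\alpha_{g,h}=[y^{2g-2}]\Bigl(2\arcsin\frac y2\Bigr)^{2h-2}, \]
where $\mu$ is the M\"obius function. We have $\alpha_{g,g}=1$ and $\alpha_{g,1}=0$. Cauchy's estimate on $|y|=1$ and on $|y|=g^{-1/2}$ gives
\[ |\alpha_{g,h}|\le C^{h+1}\qquad\text{and}\qquad|\alpha_{g,g-j}|\le Cg^j. \]

The previous proof shows that $N_{g,d}\ge C^{-1}M_g/\sqrt k$ for large $d$. Since $V_*\le s_*\le3\varepsilon$, we may shrink $\varepsilon$ so that
\begin{equation}\label{eqn:lower}
N_{g,d}\ge(2g)!\,e^{t_cd}.
\end{equation}

Consider first the terms with $r=1$. For $2\le h<g$, compute $N_{h,d}$ on the contour used for genus $g$. By~\eqref{eqn:dominate} and Lemma~\ref{lem:propagate},
\[ |N_{h,d}|\le Cc_h(4\pi^2/V_*)^{2h-2}e^{dt_*}s_*. \]
By~\eqref{eqn:ratio} and $V_*\le Cg/d$, it follows that
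\[ |N_{g-j,d}|\le C\sqrt g\,(C/d)^{2j}N_{g,d}. \]
So these terms contribute $O(g^{3/2}/d^2)N_{g,d}$ in total.

For $h=0$, equation~\eqref{eqn:yukawa} and Lemma~\ref{lem:local} give $(Q\partial_Q)^3F_0=O(1/|s|)$. Integrating on $\Re s=1/d$ gives $N_{0,d}=O(d^{-3}e^{t_cd}\log d)$. This is negligible by~\eqref{eqn:lower}.

Now consider $r\ge2$. Lemmas~\ref{lem:disc} and~\ref{lem:propagate} give $|N_{h,m}|\le C^{h+1}(2h)!\,e^{3t_cm/2}$ for all $h$ and $m$. So these terms add up to at most
\[ C^gd^{2g+2}(2g)!\,e^{3t_cd/4}. \]
By~\eqref{eqn:lower}, this is $o(N_{g,d})$ when $g\le\varepsilon d/\log d$ and $\varepsilon$ is small.

If $d$ is prime, only $r=d$ occurs. The degree one invariants are the coefficients of $2875\,(2\sin\frac\lambda2)^{-2}$, so they are bounded. These terms therefore add up to at most $C^gd^{2g}\le C^g(2g)!\,e^d$. By~\eqref{eqn:tc} and~\eqref{eqn:lower}, this is $o(N_{g,d})$ when $g\le\varepsilon d$ and $\varepsilon$ is small.
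\end{proof}

\begin{rmk}
For composite $d$ and $d/\log d\ll g\le\varepsilon d$, our estimates do not control the multiple covers of curves of small degree. This is the only reason for the restriction in Theorem~\ref{thm:gv}.
\end{rmk}

\end{document}
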